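\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bbS}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\RL}{\mathcal R_\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\tht}{\theta}

\begin{document}

\title[Bistable and Ignition Reactions in Random Media]{Propagation of Bistable and Ignition Reactions in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove stochastic homogenization for $u_t=\Delta u+f(x,u,\omega)$ in every dimension $d$, for bistable and ignition reactions built from i.i.d.\ random variables. The main assumption is that the most reactive realization of the medium is spatially homogeneous. Examples include the Nagumo equation with i.i.d.\ thresholds having a H\"older continuous law, and ignition reactions with i.i.d.\ amplitudes of any bounded, uniformly positive law. On scale $\eps^{-1}$, the region where $u\approx1$ follows a deterministic Hamilton-Jacobi equation, with error $\eps^{1/4-}$ for arbitrary bounded initial sets.

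In several dimensions, such results were previously available for ignition reactions with $d\le3$. The obstacle in the remaining cases is that, in deterministic media, intermediate values of $u$ can run linearly far ahead of values close to 1. We show that in our random media the transition zone almost surely has at most polylogarithmic width.
\end{abstract}

\maketitle

\section{Introduction and Motivation}

The reaction-diffusion equation
\begin{equation}\label{eq}
u_t=\Delta u+f(x,u,\omega)\qquad\text{on }(0,\infty)\times\R^d
\end{equation}
describes how the state $u=1$ invades the state $u=0$ in a disordered environment $\omega$. Two classes of reactions will concern us. {\it Ignition reactions} vanish for small $u$ and model combustion. {\it Bistable reactions} make both 0 and 1 stable, and model phase transitions and populations with an Allee effect.

A central question about \eqref{eq} is whether the disorder averages out over long distances. Let $u_\eps(t,x):=u(t/\eps,x/\eps)$, where $u$ is the solution with $u_\eps(0,\cdot)=\chi_A$. One says that \eqref{eq} {\it homogenizes} if $u_\eps$ almost surely converges to the characteristic function of a deterministic set, whose boundary moves with a normal velocity $c^*(e)$ depending only on the outer normal $e$. The time at which this set reaches $x$ is then $\tau_{\bar A}(x)$, where for closed $S\neq\emptyset$ we let $\tau_S$ be the non-negative viscosity solution of
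\begin{equation}\label{hj}
c^*\left(\frac{\nabla\tau_S}{|\nabla\tau_S|}\right)|\nabla\tau_S|=1\quad\text{on }\R^d\setminus S,\qquad \tau_S=0\quad\text{on }S.
\end{equation}

For KPP reactions this question can be studied by linearization at $u=0$; see G\"artner, Freidlin \cite{GF} and Lions, Souganidis \cite{LS}. No such tool exists for the reactions considered here. Results for $d=1$ appear in \cite{NR,VV,Z2}, and for periodic media in \cite{BS,LZ}. In random media with $d\ge2$, homogenization has been proved for ignition reactions when $d\le3$. This was done by Lin, Zlato\v s \cite{LZ} for isotropic media, and by Zhang, Zlato\v s \cite{ZZ1,ZZ2} for media with a finite range of dependence. (Sharp interface models were treated by Armstrong, Cardaliaguet \cite{AC} and Fischer, Ingmanns \cite{FI}.) We know of no stochastic homogenization theorem for bistable reactions with $d\ge2$, and of only conditional ones for ignition reactions with $d\ge4$.

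The reason is the {\it width of the transition zone}
\[
L_{u,\eta}(t):=\inf\big\{L>0\,\big|\,\{u(t,\cdot)\ge\eta\}\subseteq B_L(\{u(t,\cdot)\ge1-\eta\})\big\},\qquad\eta\in(0,\tfrac12),
\]
where $B_L(A)$ is the open $L$-neighborhood of $A$. Homogenization for bounded $A$ forces $L_{u,\eta}(t)=o(t)$. Zlato\v s \cite{Z1} proved that $L_{u,\eta}(t)$ stays bounded for ignition reactions in dimensions $d\le3$, and \cite{LZ,ZZ1,ZZ2} all rest on this theorem. He also showed that the width can grow linearly for ignition reactions when $d\ge4$ \cite{Z1}, and for periodic bistable reactions already when $d=1$ \cite{Z2}. In both examples an intermediate equilibrium invades 0 faster than it is itself invaded by 1. Whether such behavior occurs in media with a finite range of dependence was left open in \cite{ZZ1}.

We show that it does not occur in a broad class of i.i.d.\ media, and that these media homogenize in every dimension. The following special case contains the two model problems.

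\begin{theorem}\label{T.model}
Let $d\ge1$, let $\psi\ge0$ be Lipschitz and compactly supported with $\sum_{k\in\Z^d}\psi(\cdot-k)\equiv1$, and let $a(x,\omega):=\sum_{k\in\Z^d}a_k\psi(x-k)$ with i.i.d.\ $a_k$. Assume one of the following.

(i) $f=u(1-u)(u-a(x,\omega))$, and the $a_k$ take values in a compact subset of $(0,\frac12)$ and have a H\"older continuous distribution function.

(ii) $f=a(x,\omega)(u-\tht_0)_+(1-u)$ with $\tht_0\in(0,1)$, and the $a_k$ take values in a compact subset of $(0,\infty)$.

Then there is a Lipschitz $c^*:\bbS^{d-1}\to(0,\infty)$ such that for any open $A\ne\emptyset$, almost surely $u_\eps\to1$ locally uniformly on $\{t>\tau_{\bar A}(x)\}$ and $u_\eps\to0$ locally uniformly on $\{t<\tau_{\bar A}(x)\}$. Moreover, if $u(0,\cdot)$ is the characteristic function of a large enough ball, then almost surely $L_{u,\eta}(t)=O((\ln t)^{2d+4})$ for each $\eta$. In case (ii) we even have $L_{u,\eta}(t)=O(\ln t)$.
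\end{theorem}

{\it Remarks.} 1. The disorder need not be small, and no isotropy or convexity is assumed.
\smallskip

2. Theorem \ref{T.hom} below gives the rate $\eps^{1/4-}$ for all bounded initial sets. This is new also for ignition reactions with $d\le3$. The rate in \cite{ZZ2}, which covers more general laws in these dimensions, is $\eps^\sigma$ with $\sigma<\frac1{16}$ and requires convex initial sets.
\smallskip

The mechanism is as follows. In a homogeneous medium, the non-constant intermediate equilibria are unstable. So an intermediate state cannot advance through a large ball on which $f$ is nearly maximal (and hence nearly homogeneous) without triggering the full transition to 1. Such balls have positive density, but the path of the intermediate state is correlated with the medium and could conceivably avoid them. We exclude this by using its speed. To stay ahead of the main front, it must repeatedly enter unexplored territory in a short time, and each such step has a definite chance of triggering the transition. As a result, its lead has an exponential tail, uniformly in time. This estimate, Theorem \ref{T.lead}, is the heart of the paper.

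Several tools are borrowed. The two distances with which we measure the lead are modeled on those in \cite{Z1}. The instability in homogeneous media comes from Liouville theorems of Liu, Wang, Wei, Wu \cite{LWWW} and Dupaigne, Farina \cite{DF}, and from an estimate of Cabr\'e, Figalli, Ros-Oton, Serra \cite{CFRS}. Local modifications of the environment are a standard device in percolation; see van den Berg, Kesten \cite{BK}. Our fluctuation bound follows the martingale method of Kesten \cite{Kes}, as developed in \cite{ACS,AC,ZZ1}. The H\"older condition in (i) plays the same role as in Wegner's estimate for random Schr\"odinger operators \cite{Weg}.

\section{The Hypotheses and the Main Results}

Our first hypothesis is deterministic.

\medskip
{\it Hypothesis (H): There are $K\ge1$ and $\tht\in(0,\frac14]$ such that for each $\omega$, the function $f(\cdot,\cdot,\omega)$ is $K$-Lipschitz on $\R^d\times[0,1]$ and non-increasing in $u$ on $[0,\tht]$ and on $[1-\tht,1]$. Moreover,
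\[
f_0(u)\le f(x,u,\omega)\le f_1(u),
\]
where $f_0,f_1$ are Lipschitz, vanish at $0$ and $1$, and satisfy the following for some $\tht_0,\tht_1\in(0,1)$.

First, $f_0\le0$ on $[0,\tht_0]$, $f_0>0$ on $(\tht_0,1)$, $\int_0^1f_0>0$, and $\liminf_{u\uparrow1}f_0(u)/(1-u)>0$.

Second, $f_1>0$ on $(\tht_1,1)$, and $f_1$ is of one of two types. In the bistable case, $f_1\in C^1$, $f_1<0$ on $(0,\tht_1)$, and $f_1'(0),f_1'(1)<0<f_1'(\tht_1)$. In the ignition case, $f_1=0$ on $[0,\tht_1]$, and if $d\ge11$, then $f_1'$ is a.e.\ bounded below by a positive constant on some interval $(\tht_1,\tht_1')$.}
\medskip

The environment is an i.i.d.\ family $\omega=(\omega_k)_{k\in\Z^d}$ with $\omega_k=(\xi_k,\zeta_k)$. Here $\xi_k$ is uniform on $[0,1]$, and $\zeta_k$ is an independent mark with values in any measurable space.

\medskip
{\it Hypothesis (R): The function $f$ is measurable, and there is $\rho\ge\sqrt d$ such that the following hold.

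(R1) We have $f(x+k,u,\omega)=f(x,u,(\omega_{k+l})_l)$ for $k\in\Z^d$. The value $f(x,u,\omega)$ depends only on the $\omega_k$ with $|k-x|\le\rho$, and it is non-decreasing in each $\xi_k$.

(R2) For each $\delta>0$ there is $p_0\in(0,1)$ such that $f(x,\cdot,\omega)\ge f_1-\delta$ whenever $\xi_k\ge1-p_0$ for all $k$ with $|k-x|\le\rho$.

(R3) One of the following holds.

\quad(a) $f(x,u,\omega)$ does not depend on $\omega$ when $u\le\tht$.

\quad(b) $f_u\le-1/K$ a.e.\ on $[0,\tht]$, and adding $\sigma>0$ to all $\xi_k$ with $|k-x|\le\rho$ (when this keeps them in $[0,1]$) increases $f(x,u,\omega)$ by at least $\sigma^K/K$ for each $u\in[\frac\tht2,1-\tht]$.}
\medskip

{\it Remarks.} 1. The essential hypothesis is (R2), which says that the most reactive state of the medium is independent of $x$. Some condition of this kind is needed for bistable reactions, since (R1) and (R3) allow periodic media and thus do not exclude the terraces of \cite{Z2}.
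\smallskip

2. Condition (R3)(a) is automatic for ignition reactions, which vanish on $[0,\tht]$.
\smallskip

3. Poisson obstacles are included. Let $f=f_1(u)-V(d(x,\mathcal P))F(u)$ satisfy (H), where $\mathcal P$ is a Poisson process, $V\ge0$ is non-increasing with compact support, and $F\ge0$ vanishes near 0. Then (R) holds if $\xi_k$ encodes (non-increasingly) the number of points in $k+[0,1)^d$, and $\zeta_k$ encodes their positions.
\smallskip

We fix any $b\in(\tht_0,1)$ with $\int_0^bf_0>0$. Below, $r_0$ is a large radius depending on $f$ and $b$, and all initial data are deterministic with values in $[0,1]$.

\begin{theorem}\label{T.width}
Assume (H) and (R), and let $u$ solve \eqref{eq} with compactly supported $u(0,\cdot)\ge b\chi_{B_{r_0}(y)}$ for some $y\in\R^d$. There is $C$, independent of $u$, such that almost surely for each $\eta\in(0,\frac12)$ and all large $t$ we have
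\[
L_{u,\eta}(t)\le C\ln t\quad\text{in case (a)},\qquad L_{u,\eta}(t)\le C(\ln t)^{2d+4}\quad\text{in case (b)}.
\]
\end{theorem}

\begin{theorem}\label{T.hom}
Assume (H) and (R). There is a Lipschitz $c^*:\bbS^{d-1}\to(0,\infty)$ such that for any $\gamma\in(\frac34,1)$ and $m\ge1$, the following holds with some $C$. If $N\ge2$ and $\emptyset\neq S\subseteq B_N(0)$ is compact, then with probability at least $1-CN^{-m}$, every solution of \eqref{eq} with
\[
b\chi_{B_{r_0}(S)}\le u(0,\cdot)\le\chi_{B_{\sqrt N}(S)}
\]
satisfies, for all $(t,x)\in[0,N]\times\R^d$,
\[
u(t,x)\ge1-N^{-m}\ \text{ if }t\ge\tau_S(x)+N^\gamma,\qquad u(t,x)\le N^{-m}\ \text{ if }t\le\tau_S(x)-N^\gamma.
\]
\end{theorem}

\begin{corollary}\label{C.hom}
Assume (H) and (R), let $A\ne\emptyset$ be open, and let $b\chi_A\le u_\eps(0,\cdot)\le\chi_A$. Then almost surely $u_\eps\to1$ locally uniformly on $\{t>\tau_{\bar A}(x)\}$ and $u_\eps\to0$ locally uniformly on $\{t<\tau_{\bar A}(x)\}$.
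\end{corollary}

We will use standard properties of \eqref{hj}, which do not require convexity \cite{CIL,Sor}. The solution $\tau_S$ exists, is Lipschitz, and is comparable to $d(\cdot,S)$. The comparison principle holds (via the transform $1-e^{-\tau}$). Hence $\tau_{nS}(nx)=n\tau_S(x)$, and $\tau_S$ is Lipschitz in $S$ with respect to Hausdorff distance. If two speed functions agree up to a factor $1+\delta$, then so do the solutions. Finally, the speed of propagation is finite because $c^*$ is Lipschitz.
\smallskip

{\it Open problems.} 1. Can (R2) be dropped for ignition reactions with $d\ge4$? It is not needed when $d\le3$ \cite{ZZ1}.
\smallskip

2. Does Theorem \ref{T.model}(i) hold for Bernoulli variables $a_k$?
\smallskip

3. What happens when thresholds above $\frac12$ are allowed, so that the medium can pin the front? Our assumption $\int_0^1f_0>0$ excludes this.

\bigskip
\noindent{\bf Organization of the Paper}
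\smallskip

Section \ref{S.prelim} collects deterministic estimates, and Section \ref{S.ball} shows that nearly homogeneous balls trigger the transition. Section \ref{S.width} contains the main estimate and the proof of Theorem \ref{T.width} in case (a). Fluctuations of arrival times are bounded in Section \ref{S.fluct}, and Theorem \ref{T.hom} in case (a) is proved in Section \ref{S.hom}. Section \ref{S.b} treats case (b) and derives Corollary \ref{C.hom} and Theorem \ref{T.model}.

\section{Preliminaries}\label{S.prelim}

All reactions are extended by 0 to $u\notin[0,1]$, all solutions take values in $[0,1]$, and $B_r:=B_r(0)$. By (R2), $f_1$ is also $K$-Lipschitz and non-increasing on $[0,\tht]$. The letter $C$ denotes large constants that may change from line to line. In this section they depend only on $d,K,f_0,b$. We begin with a version of the spreading result of Aronson, Weinberger \cite{AW}.

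\begin{lemma}\label{L.phi}
There are $r_0,c_0>0$ and a Lipschitz $\phi:\R^d\to[0,b]$, with $\phi(0)=b$ and $\phi=0$ outside $B_{r_0}$, such that the solution of $U_t=\Delta U+f_0(U)$ with $U(0,\cdot)=\phi$ satisfies $U\ge\phi$ and
\[
U(t,x)\ge1-Ce^{-t/C}\qquad\text{for }|x|\le c_0t.
\]
\end{lemma}

\begin{proof}
Let $g''+\nu g'+f_0(g)=0$, $g(0)=b$, $g'(0)=0$. If $\nu=0$, then $(g')^2=2\int_g^bf_0$, so $g$ reaches 0 at some $s_0$ and $g'<0$ on $(0,s_0]$. The same is therefore true for some small $\nu>0$, which we fix. Extend $g$ by $b$ to the left of 0 and by 0 to the right of $s_0$. Then $g(|x|-2d/\nu-\nu t/2)$ is a sub-solution, and we let $\phi$ be its initial value. Thus $U\ge\phi$, and $U\ge b$ for $|x|\le\nu t/2$.

On this cone, $v:=1-U$ satisfies $v_t\le\Delta v-\lambda^2v$ for some $\lambda>0$. For $|x|\le\nu t/8$, compare $v(s,z)$ on $[t/2,t]\times B_{\nu t/8}(x)$ with
\[
e^{-\lambda^2(s-t/2)}+2e^{-\lambda\nu t/(8\sqrt d)}\sum_i\cosh\lambda(z_i-x_i).
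\]
This gives the claim with $c_0:=\nu/8$.
\end{proof}

\begin{lemma}\label{L.loc}
Let $v,w$ be solutions with Lipschitz reactions $g,\tilde g$, where $g$ is $K'$-Lipschitz in $u$. Assume that for some $\alpha\ge0$ we have $v(0,\cdot)\le w(0,\cdot)+\alpha$ and $g(\cdot,u+\alpha)\le\tilde g(\cdot,u)$ on $B_r(x)$, for all $u\in[0,1]$. Then
\[
v(t,x)\le w(t,x)+\alpha+2d\,e^{(K'+1)t-r/\sqrt d}.
\]
\end{lemma}

\begin{proof}
The function $w(t,z)+\alpha+2e^{(K'+1)t-r/\sqrt d}\sum_i\cosh(z_i-x_i)$ is a super-solution for $g$ on $B_r(x)$, and it is at least 1 on $\partial B_r(x)$.
\end{proof}

For closed $S\neq\emptyset$, let $u^S$ solve \eqref{eq} with initial datum $\phi_S:=\sup_{y\in S}\phi(\cdot-y)$. Lemma \ref{L.phi} gives $u^S(t,\cdot)\ge\phi_S$, so $u^S_t\ge0$. Also $u^S<1$. By parabolic regularity, $u^S$ is uniformly Lipschitz in $x$ for $t\ge0$, and in $t$ for $t\ge1$. Define the {\it burned set} and the {\it arrival time}
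\[
\Gamma(t):=\{y\,|\,u^S(t,\cdot)\ge\phi(\cdot-y)\},\qquad T^S(x):=\min\{t\ge0\,|\,x\in\Gamma(t)\}.
\]
The sets $\Gamma(t)$ are closed, contain $S$, and increase with $t$.

\begin{lemma}\label{L.arr}
There are $\eps_0>0$ and $C_0\ge1$ such that the following hold for each $\omega$.

(i) If $y\in\Gamma(t)$, then $u^S(t+s,x)\ge1-Ce^{-s/C}$ for $|x-y|\le c_0s$, and $T^S(x)\le t+|x-y|/c_0+C$ for all $x$.

(ii) If $t\ge1$ and $u^S(t,x)\ge1-2\eps_0$, then $x\in\Gamma(t)$. Conversely, $u^S(T^S(x)+C,x)\ge1-\eps_0$.

(iii) We have $d(x,S)/C-C\le T^S(x)\le C(d(x,S)+1)$.

(iv) If $s>0$ and $S'\cap B_r(x)\subseteq B_s(S)$ with $r\ge C_0(\min\{d(x,S),d(x,S')\}+1)$, then $T^S(x)\le T^{S'}(x)+C(s+1)$.
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{L.phi}, and it gives the second claim in (ii). The first claim in (ii) follows by compactness, because the strong maximum principle shows that a solution equal to 1 at $(t,x)$ equals 1 at all points at time $t$. Part (iii) follows from (i) and from Lemma \ref{L.loc} with $w=0$.

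In (iv) we may assume $T^{S'}(x)\le T^S(x)$, so that $t:=T^{S'}(x)+C\le Cr/C_0$. By (i), we have $u^S(C(s+1),\cdot)\ge\phi_{S'}$ on $B_{r-r_0}(x)$. If $C_0$ is large, Lemma \ref{L.loc} yields $u^S(t+C(s+1),x)\ge u^{S'}(t,x)-\eps_0\ge1-2\eps_0$. Now apply (ii).
\end{proof}

\section{Nearly Homogeneous Balls Trigger the Transition}\label{S.ball}

This section is deterministic. We first consider the homogeneous reaction $f_1$.

\begin{lemma}\label{L.liou}
Let $w_t=\Delta w+f_1(w)$ on $(0,\infty)\times\R^d$, with $w_t\ge0$, $w_t\not\equiv0$, and $\sup w>\tht_1$. Then $w(t,\cdot)\to1$ locally uniformly as $t\to\infty$.
\end{lemma}

\begin{proof}
The limit $p$ solves $\Delta p+f_1(p)=0$. Assume that $p\not\equiv1$. Then $0<p<1$, and $p$ is not constant because $\sup p>\tht_1$.

For each $t>0$, the function $v:=p-w(t,\cdot)$ is positive by the strong maximum principle. It satisfies $\Delta v+V_tv=-w_t\le0$, where $V_t:=(f_1(p)-f_1(w))/v\ge-K$. Hence $\int V_t\varphi^2\le\int|\nabla\varphi|^2$ for all $\varphi\in C_c^\infty$. By Fatou's lemma, $p$ is {\it stable}:
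\begin{equation}\label{stable}
\int f_1'(p)\varphi^2\le\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\R^d),
\end{equation}
where $f_1'(u):=\liminf_{h\to0}(f_1(u+h)-f_1(u))/h$. We show that this is impossible.
\smallskip

{\bf Bistable case:} This is the theorem of \cite{LWWW}; we include a proof under our hypotheses. By \eqref{stable}, there is $v>0$ with $\Delta v+f_1'(p)v=0$. Each $\partial_ip$ solves the same equation, so ${\rm div}(v^2\nabla(\partial_ip/v))=0$. Let $Q:=v^2|\nabla(\nabla p/v)|^2$. As in \cite{BCN}, the Caccioppoli inequality gives
\begin{equation}\label{cacc}
\int Qe^{-\eps|x|}\le\eps^2\int|\nabla p|^2e^{-\eps|x|}\qquad\text{for all }\eps>0.
\end{equation}
Let $\lambda^2:=\min\{|f_1'(0)|,|f_1'(1)|\}$. We claim that for each $\sigma>0$ there is $n$ such that for all $y\in\R^d$,
\begin{equation}\label{local}
\int_{B_1(y)}|\nabla p|^2\le n\int_{B_n(y)}Q+\sigma\int|\nabla p|^2e^{-\lambda|x-y|}.
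\end{equation}
Otherwise let $y_n$ violate this, and let $m_n^2$ be the left-hand side at $y_n$. By elliptic estimates and the Harnack inequality, the functions $p(\cdot+y_n)$, $\nabla p(\cdot+y_n)/m_n$, and $v(\cdot+y_n)/v(y_n)$ converge in $C^1_{\rm loc}$ along a subsequence, to some $\bar p$, $X\not\equiv0$, and $\bar v>0$. Moreover, $\int|X|^2e^{-\lambda|x|}\le1/\sigma$, and $X=\bar vq$ for a constant vector $q\neq0$. Since $X$ is curl-free, $\bar v$ depends only on $q\cdot x$.

If $\bar p$ is not constant, then $\nabla\bar p$ is a multiple of $X$. So $\bar p$ is a strictly monotone one-dimensional solution, and it connects two zeros of $f_1$ between which $f_1$ has integral 0. There are no such zeros. If $\bar p$ is constant, then it is a zero of $f_1$, and $\bar v''+f_1'(\bar p)\bar v=0$. As $\bar v>0$, we must have $\bar p\in\{0,1\}$. But then $\bar v$ grows at least like $e^{\lambda|x|}$ in one direction, contradicting the bound on $X$. This proves \eqref{local}.

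Now integrate \eqref{local} against $e^{-\eps|y|}$ with $\eps\le\min\{1,\lambda/2\}$, and use \eqref{cacc}. We obtain
\[
\int|\nabla p|^2e^{-\eps|x|}\le(C_\sigma\eps^2+C\sigma)\int|\nabla p|^2e^{-\eps|x|}.
\]
Choosing first $\sigma$ and then $\eps$ small gives $\nabla p\equiv0$, a contradiction.
\smallskip

{\bf Ignition case, $d\le10$:} By \cite[Theorem 1]{DF}, in these dimensions any stable solution that is bounded below is constant, provided the nonlinearity is locally Lipschitz and non-negative.
\smallskip

{\bf Ignition case, $d\ge11$:} Here $p$ is superharmonic. So $p-m$ is the Newtonian potential of $\mu:=f_1(p)\,dx$, where $m:=\inf p$, and the averages $p_r$ of $p$ over $B_r$ converge to $m$ as $r\to\infty$. By the strong maximum principle, some translates of $p$ converge locally uniformly to $m$. Hence $f_1(m)=0$ and $m\le\tht_1$. If $m=\tht_1$, then $\tht_1<p<\tht_1'$ on arbitrarily large balls, which contradicts \eqref{stable}.

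So $m<\tht_1$. Let $O(r)$ be the average of $|p-p_r|$ over $B_r$, so that $O(r)\to0$. By \cite[Theorem 1.2]{CFRS}, a stable solution $v$ in $B_1$ with a non-negative locally Lipschitz nonlinearity satisfies $\|\nabla v\|_{L^2(B_{1/2})}\le C\|v\|_{L^1(B_1)}$, in any dimension. After scaling, this and the Poincar\'e inequality give
\[
\int_{B_{2r}}\big(|\nabla p|^2+r^{-2}|p-p_{2r}|^2\big)\le Cr^{d-2}O(4r)^2.
\]
Test the equation with $(p-p_{2r})\varphi^2$, where $\varphi$ is a cutoff between $B_r$ and $B_{2r}$. For large $r$ we have $p-p_{2r}\ge(\tht_1-m)/2$ on the support of $\mu$, so $r^{2-d}\mu(B_r)\le CO(4r)^2$, with $C$ depending on $m$.

On the other hand, $|\nabla p(x)|\le C\int|x-y|^{1-d}d\mu(y)$, so the Poincar\'e inequality gives
\[
O(r)\le C\sum_{k\ge0}2^{-k}(2^kr)^{2-d}\mu(B_{2^kr})\le C\sup_{r'\ge r}O(r')^2
\]
for large $r$. Since $O(r)\to0$, it follows that $O(r)=0$ for all large $r$. Thus $p$ is constant, a contradiction.
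\end{proof}

We now fix $\kappa:=c_0/16$, a level $\tht_*\in(\tht_1,1)$ such that $f_1(u)\le\kappa^2u$ on $[0,\tht_*]$, and $\eta_0:=\frac12(1-e^{-4\kappa^2})\tht_*$.

\begin{lemma}\label{L.ign}
There are $R\ge2$ and $\delta>0$ such that the following holds. Let $g,\hat g$ be $2K$-Lipschitz reactions vanishing at $u=0,1$, with $g\le f_1$ everywhere and $\hat g\ge f_1-\delta$ for $x\in B_R(z)$. Let $v$ be a solution for $g$ on $[t-2,t]\times\R^d$ with $v_t\ge0$ and
\begin{equation}\label{rise}
v(t,z)\ge\tht_*,\qquad v(t,z)-v(t-1,z)\ge\eta_0.
\end{equation}
If $\hat v$ is a solution for $\hat g$ with $\hat v(t,\cdot)\ge v(t,\cdot)$, then $\hat v(t',z)\ge1-\eps_0$ for some $t'\in[t,t+R]$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $v_n,\hat v_n$ with $(t,z)=(0,0)$, $R=n$, and $\delta=1/n$. We may assume $\hat v_n(0,\cdot)=v_n(0,\cdot)$. By parabolic regularity, along a subsequence they converge to $v$ and $\hat v$ with the following properties. The function $v$ solves the equation on $(-2,0]\times\R^d$ with some Lipschitz $g\le f_1$, and it satisfies $v_t\ge0$ and \eqref{rise}. The function $\hat v$ is a super-solution for $f_1$ with $\hat v(0,\cdot)=v(0,\cdot)$, and $\hat v(t,0)\le1-\eps_0$ for all $t\ge0$.

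By \eqref{rise} and the strong maximum principle, $v_t(0,\cdot)>0$. Therefore $\Delta v+f_1(v)>0$ at time 0. The solution $w$ for $f_1$ with initial datum $v(0,\cdot)$ thus satisfies the hypotheses of Lemma \ref{L.liou}. Hence $\hat v(t,0)\ge w(t,0)\to1$, a contradiction.
\end{proof}

\section{Width of the Transition Zone}\label{S.width}

To treat both cases of (R3), we work in Sections \ref{S.width}--\ref{S.hom} with the following class. For $\Lambda\ge\max\{1,|\ln b|\}$, let $\RL$ consist of all $f$ such that:
\begin{itemize}
\item (H) and (R1) hold, and $f_1$ is $K$-Lipschitz;
\item (R2) holds for the single number $\delta$ from Lemma \ref{L.ign}, with some $p_0$;
\item $f(x,u,\omega)$ does not depend on $\omega$ when $u\le e^{-\Lambda}$.
\end{itemize}
In case (a) we have $f\in\RL$ for a fixed $\Lambda$. From now on, constants may depend on $d,K,\tht,f_0,f_1,b,\rho,p_0$, {\it but not on $\Lambda$}.

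Let $f\in\RL$, let $S$ be compact, and let $u:=u^S$. The {\it explored set} at time $t$ is the finite set
\[
\Xi(t):=\big\{k\in\Z^d\,\big|\,|k-x|\le\rho\text{ for some $x$ with }u(t,x)\ge e^{-\Lambda}\big\}.
\]
It increases with $t$, and $\Gamma(t)\subseteq\bar B_\rho(\Xi(t))$. If $\omega'=\omega$ on $\Xi(t,\omega)$, then $u(\cdot,\cdot,\omega)$ also solves \eqref{eq} for $\omega'$ up to time $t$, so the two solutions coincide there. Consequently, the event $\{\Xi(t)=\Xi\}$ depends only on $\omega|_\Xi$.

Let $\F_t$ be the $\sigma$-algebra generated by $\Xi(t)$ and $\omega|_{\Xi(t)}$. It follows that $(\F_t)$ is a filtration to which $u$ is adapted, and that given $\F_t$, the $\omega_k$ with $k\notin\Xi(t)$ are i.i.d.\ with their original law.

Let $\langle z\rangle:=(|z|^2+d^2\kappa^{-2})^{1/2}$, so that $\Delta e^{\kappa\langle z\rangle}\le2\kappa^2e^{\kappa\langle z\rangle}$. In analogy with \cite{Z1}, define
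\[
Z_x(t):=d(x,\Gamma(t)),\qquad Y_x(t):=\sup\big\{Y\,\big|\,u(t,\cdot)\le e^{\kappa(\langle\cdot-x\rangle-Y)}\big\}.
\]
Roughly speaking, $Y_x$ is the distance from $x$ to the intermediate values of $u$, so $D_x:=Z_x-Y_x$ is their {\it lead} over the burned set, as seen from $x$. Both $Z_x(t)$ and $Y_x(t)$ are non-negative, non-increasing in $t$, and 1-Lipschitz in $x$. With $C_1:=(K+2\kappa^2)/\kappa$, we have
\begin{equation}\label{Y}
Y_x(0)\ge d(x,S)-r_0,\qquad Y_x(t+s)\ge Y_x(t)-C_1s,\qquad \kappa Y_x(t)\le d+|\ln u(t,x)|.
\end{equation}
The second inequality follows from $f\le Ku$ and the comparison principle. In particular, $D_x(0)\le r_0$ and $D_x(t+s)\le D_x(t)+C_1s$.

\begin{theorem}\label{T.lead}
For $f\in\RL$, any compact $S\neq\emptyset$, any $x\in\R^d$, and any $t,\ell\ge0$, we have
\[
\PP(D_x(t)\ge\ell)\le C\Lambda^d\exp\left(-\frac{\ell}{C\Lambda^{d+1}}\right).
\]
\end{theorem}

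\begin{proof}
We drop the index $x$. Let $h:=C_2\Lambda$ and $s:=C_3\Lambda$, where first $C_2$ and then $C_3$ are chosen large. Consider a time step $[t_0,t_0+s]$, and let $Y_0:=Y(t_0)$. Probabilities in Steps 1--3 are conditioned on $\F_{t_0}$.
\smallskip

{\bf Step 1: Slow and fast steps.} Let
\[
w(t,z):=\exp\big(\kappa[\langle z-x\rangle-Y_0+h+4\kappa(t-t_0)]\big).
\]
Call the step {\it slow} if $u<w$ on $[t_0,t_0+s-R]\times\R^d$, and {\it fast} otherwise. In a slow step, \eqref{Y} gives $Y(t_0+s)\ge Y_0-h-c_0s/4-C_1R$. Lemma \ref{L.arr}(i) always gives $Z(t_0+s)\le(Z(t_0)-c_0(s-C))_+$. So if $C_3$ is large, then
\begin{equation}\label{slow}
D(t_0+s)\le\max\{D(t_0)-c_0s/2,\,0\}\qquad\text{in a slow step.}
\end{equation}

In a fast step, let $(t,z)$ be a point at which $u$ first touches $w$. It exists because $w(t,z)>1$ for large $|z|$. We have $t\ge t_0+2$ by \eqref{Y} if $h>2C_1$. Also $|z-x|\le Y_0-h$, because $w(t,z)=u(t,z)<1$. At this point,
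\[
f_1(u)\ge u_t-\Delta u\ge w_t-\Delta w\ge2\kappa^2u>0,
\]
so $u(t,z)>\tht_*$. Finally, $u(t-1,z)\le w(t-1,z)=e^{-4\kappa^2}u(t,z)$. Thus
\begin{equation}\label{fast}
u(t,z)\ge\tht_*,\qquad u(t,z)-u(t-1,z)\ge2\eta_0.
\end{equation}

{\bf Step 2: Localization.} Let $\mathcal Y:=\{y\in\Z^d\,|\,|y-x|\le Y_0-h+\sqrt d\}$ and $Q_y:=y+[0,1]^d$. Let $L:=Cs$, and let $\varphi_y$ be a 1-Lipschitz cutoff that equals 1 on $B_L(y)$ and 0 outside $B_{L+1}(y)$. Let $v^y$ be the solution with $v^y(t_0,\cdot)=u(t_0,\cdot)$ for the $2K$-Lipschitz reaction $\varphi_yf+(1-\varphi_y)f_1$.

This reaction lies between $f$ and $f_1$. So $v^y\ge u\ge v^y(t_0,\cdot)$ for times $t\ge t_0$, and hence $v^y_t\ge0$. If the constant in $L$ is large, Lemma \ref{L.loc} shows that
\begin{equation}\label{close}
0\le v^y-u\le\min\{\eta_0,\eps_0\}\qquad\text{on }[t_0,t_0+s]\times Q_y.
\end{equation}

Let $E_y$ be the event that $v^y$ satisfies \eqref{rise} at some $(t,z)\in[t_0+2,t_0+s-R]\times Q_y$. Let $I_y$ be the event that $v^y(t_0+s,z)\ge1-\eps_0$ for some $z\in Q_y$. Call the step {\it successful} if $Z(t_0+s)\le Y_0$. By \eqref{fast}, \eqref{close}, and Lemma \ref{L.arr}(ii),
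\begin{equation}\label{incl}
\{\text{fast}\}\subseteq\bigcup_{y\in\mathcal Y}E_y,\qquad\bigcup_{y\in\mathcal Y}I_y\subseteq\{\text{successful}\}.
\end{equation}
Given $\F_{t_0}$, the events $E_y,I_y$ depend only on the $\omega_k$ with $|k-y|\le L+1+\rho$.
\smallskip

{\bf Step 3: Success is comparably likely to a fast step.} Fix $y\in\mathcal Y$, and consider the indices $k$ with $|k-y|\le R+\rho+\sqrt d$. If $C_2$ is large, every point $z$ within distance $\rho$ of such $k$ satisfies $\langle z-x\rangle<Y_0-\Lambda/\kappa$, and hence $u(t_0,z)<e^{-\Lambda}$. So none of these $k$ belongs to $\Xi(t_0)$.

Let $\hat\omega$ be obtained from $\omega$ by replacing each of these $\xi_k$ with $1-p_0(1-\xi_k)\ge\xi_k$. This does not change $u(t_0,\cdot)$, and it can only increase $v^y$. The new reaction is at least $f_1-\delta$ on $B_R(z)$ for each $z\in Q_y$. So by Lemma \ref{L.ign}, $\omega\in E_y$ implies $\hat\omega\in I_y$.

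The law of $\hat\omega$ is the law of $\omega$ conditioned on all these $\xi_k$ being at least $1-p_0$. That event has probability at least $p_1:=p_0^C$, with $C$ independent of $\Lambda$. Therefore $\PP(I_y)\ge p_1\PP(E_y)$.

Let $M:=\lceil2(L+1+\rho)\rceil+1$, and split $\mathcal Y$ into its residue classes modulo $M\Z^d$. By \eqref{incl}, one class $\mathcal Y'$ satisfies $\PP(\bigcup_{\mathcal Y'}E_y)\ge M^{-d}\PP(\text{fast})$. Events indexed by different $y\in\mathcal Y'$ are independent. Hence
\[
\PP\Big(\bigcup_{\mathcal Y'}I_y\Big)\ge1-\prod_{\mathcal Y'}\big(1-p_1\PP(E_y)\big)\ge p_1\PP\Big(\bigcup_{\mathcal Y'}E_y\Big),
\]
where we used that the middle expression is concave in $p_1\in[0,1]$. We conclude that
\begin{equation}\label{succ}
\PP(\text{successful})\ge q\,\PP(\text{fast}),\qquad q:=\Lambda^{-d}/C.
\end{equation}

{\bf Step 4: An exponential moment.} After a successful step we have $D(t_0+s)\le C_1s$ by \eqref{Y}. Let $P_1$ be the conditional probability that the step is successful, and $P_2$ the conditional probability that it is fast but not successful. By \eqref{succ}, $P_2\le(P_1+P_2)/(1+q)$.

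Let $\lambda:=q/(4C_1s)$. Using \eqref{slow} and $D(t_0+s)\le D(t_0)+C_1s$, we obtain
\begin{align*}
\E\big[e^{\lambda D(t_0+s)}\,\big|\,\F_{t_0}\big]&\le e^{q/4}+e^{\lambda D(t_0)}\big[(1-P_1-P_2)e^{-\lambda c_0s/2}+P_2e^{q/4}\big]\\
&\le2+e^{\lambda D(t_0)}\max\left\{e^{-\lambda c_0s/2},\frac{e^{q/4}}{1+q}\right\}\le2+\left(1-\frac qC\right)e^{\lambda D(t_0)}.
\end{align*}
Since $D(0)\le r_0$, iteration gives $\E e^{\lambda D(js)}\le C/q$ for all integers $j\ge0$. The same bound then holds at all times, and Chebyshev's inequality finishes the proof.
\end{proof}

Let $N$ be large, let $W\in[\ln N,N]$, and let $S\subseteq B_{N^2}$ be compact. We say that $u^S$ is {\it $(N,W)$-good} if $D_x(t)\le W$ for all integers $t\in[0,N^2]$ and all $x\in\Z^d\cap B_{N^3}$. By Theorem \ref{T.lead},
\begin{equation}\label{good}
\PP\big(u^S\text{ is not $(N,W)$-good}\big)\le CN^{3d+2}\Lambda^d\exp\left(-\frac W{C\Lambda^{d+1}}\right).
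\end{equation}
Good solutions are stable under small perturbations. The proof uses a change of time, in the spirit of \cite{FM,ZZ1}.

\begin{lemma}\label{L.good}
There is $C_*$ such that the following hold with $\alpha:=e^{-C_*W}$, whenever $N$ is large and $u:=u^S$ is $(N,W)$-good.

(i) If $t,s,\ell\in[0,N^2]$ and $u(t+s,x)\ge e^{-\ell}$, then $Z_x(t)\le C(W+s+\ell)$.

(ii) Let $t_1\ge W$. Let $v$ be a solution for a Lipschitz reaction $g$ that vanishes for $u\ge1$ and coincides with $f(x,\cdot,\omega)$ at all $x$ where $u(t_1,x)<1-\alpha$. If $v(0,\cdot)\le u(t_1,\cdot)+\alpha$, then
\[
v(t,\cdot)\le u(t_1+t+1,\cdot)+\alpha\qquad\text{whenever }t_1+t+1\le N^2.
\]
\end{lemma}

\begin{proof}
(i) By \eqref{Y}, we have $Y_x(t)\le C(1+s+\ell)$ and $|x|\le CN^2$. Goodness at a nearby lattice point and at time $\lfloor t\rfloor$ gives $D_x(t)\le W+C$.

(ii) We first claim that, with $C$ independent of $C_*$,
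\begin{equation}\label{ut}
u_t(t,x)\ge e^{-CW}\qquad\text{if }t\in[W,N^2]\text{ and }u(t,x)\in[\tfrac\tht2,1-\tht].
\end{equation}
Let $t':=(t-C'W)_+$ with $C'$ large. Then $u(t',x)\le\tht/4$. Indeed, otherwise either $t'=0$ and $x\in B_{r_0}(S)$, or $t'=t-C'W$ and $Z_x(t')\le CW$ by (i). In both cases Lemma \ref{L.arr}(i) would give $u(t,x)>1-\tht$.

By the Lipschitz bounds on $u$, there is a constant $r\in(0,1)$ such that $u(t-r,\cdot)-u(t',\cdot)\ge\tht/8$ on $B_r(x)$. The function $u_t\ge0$ is a super-solution for $\partial_t-\Delta+K$. So with $G$ the heat kernel,
\[
u_t(t,x)\ge e^{-K(t-s)}\int_{B_r(x)}G_{t-s}(x-z)\,u_t(s,z)\,dz\qquad\text{for }s\in(t',t-r).
\]
Averaging over $s$ proves \eqref{ut}.

Choose $C_*$ so that $N^{-2}e^{-CW}\ge K\alpha$. Let $\bar u(t,x):=u(t_1+(1+N^{-2})t,x)+\alpha$. Then
\[
\bar u_t-\Delta\bar u=N^{-2}u_t+f(x,u,\omega)\ge f(x,u+\alpha,\omega),
\]
with $u,u_t$ evaluated at the shifted time. The inequality follows from \eqref{ut} when $u\in[\frac\tht2,1-\tht]$, and from the monotonicity in (H) otherwise. At points $x$ where $g$ differs from $f$ we have $\bar u\ge1$, so both reactions vanish at $\bar u$. Thus $\bar u$ is a super-solution for $g$, and the claim follows.
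\end{proof}

\begin{proof}[Proof of Theorem \ref{T.width} in case (a)]
Let $S:=\{y\}$, let $u^S$ be $(N,W)$-good, and let $N$ be large depending on $\eta$ and $u(0,\cdot)$. By Lemma \ref{L.arr}(i) we have $u(0,\cdot)\le u^S(CW,\cdot)+\alpha$. So Lemma \ref{L.good}(ii) gives
\[
u^S(t,\cdot)\le u(t,\cdot)\le u^S(t+CW,\cdot)+\alpha\qquad\text{for }t\le N.
\]
If $t\in[N/2,N]$, $W\le N/2$, and $u(t,x)\ge\eta$, then $Z_x(t-W)\le CW$ by Lemma \ref{L.good}(i). On $\Gamma(t-W)$ we have $u(t,\cdot)\ge1-\eta$ by Lemma \ref{L.arr}(i). Hence
\begin{equation}\label{LW}
L_{u,\eta}(t)\le CW\qquad\text{for }t\in[N/2,N].
\end{equation}
Now take $N=2^n$ and $W=C\ln N$ with $C$ large, and apply \eqref{good} and the Borel-Cantelli lemma.
\end{proof}

\section{Fluctuations of Arrival Times}\label{S.fluct}

Fix $\beta\in(0,\frac1{100})$, on which constants may now also depend. Let $f\in\RL$, let $N$ be large with $\Lambda\le(\ln N)^2$, and let $W:=N^\beta$. We say that an event has {\it overwhelming probability} if its complement has probability at most $C_mN^{-m}$ for each $m$. By \eqref{good}, this is the case for $(N,W)$-goodness.

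For deterministic closed $S\neq\emptyset$, let
\[
\Phi(S,x):=\E\,T^S(x).
\]
Below we also evaluate this deterministic function at random sets. The second claim in the next result is an approximate dynamic programming principle.

\begin{proposition}\label{P.fluct}
Let $\emptyset\ne S\subseteq B_N$ be compact. With overwhelming probability, for all $x\in B_N$ and all integers $j\in[0,N]$ we have
\begin{align}
|T^S(x)-\Phi(S,x)|&\le N^{3\beta}(1+\Phi(S,x))^{1/2},\label{conc}\\
|(T^S(x)-j)_+-\Phi(\Gamma(j),x)|&\le N^{3\beta}(1+\Phi(\Gamma(j),x))^{1/2}.\label{dpp}
\end{align}
\end{proposition}

\begin{proof}
By Lemma \ref{L.arr}(i), arrival times change by at most $C$ when $x$ moves by $\sqrt d$. By a union bound, it therefore suffices to prove the estimates for fixed $x$ and $j$, with $CN^{2\beta}$ in place of $N^{3\beta}$. Let $u:=u^S$, $T:=T^S(x)$, and $J:=\lceil C(d(x,S)+1)\rceil$, so that $T\le J\le CN$.
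\smallskip

{\bf Step 1: Restarting at time $j$.} Let $j\le CN$ and $\Xi:=\Xi(j)$. Then $\Xi\subseteq B_{CN}$ by \eqref{Y}. Let $\tilde\omega$ agree with $\omega$ outside $\Xi$, and with an independent copy of $\omega$ on $\Xi$. Given $\F_j$, it has the original law. Let $\tilde u$ and $\tilde T$ be $u^\Xi$ and $T^\Xi(x)$ for the environment $\tilde\omega$. Then $\tilde T\le CN$ and $\E[\tilde T\,|\,\F_j]=\Phi(\Xi,x)$.

With overwhelming probability, both $u$ and $\tilde u$ are $(N,W)$-good. Assume that they are. The two reactions agree outside $\Sigma:=\bar B_{\rho+r_0}(\Xi)$. Lemma \ref{L.good}(i) gives
\begin{equation}\label{sets}
\Sigma\cup\Xi(j+1)\cup\{u(j,\cdot)\ge\alpha\}\subseteq B_{CW}(\Gamma(j)),\qquad\text{while}\qquad\Gamma(j)\subseteq\Sigma.
\end{equation}

By Lemma \ref{L.arr}(i), we have $u(j+CW,\cdot)\ge1-\alpha$ on $\Sigma$, and so $\tilde u(0,\cdot)\le u(j+CW,\cdot)$. Lemma \ref{L.good}(ii) for $u$ and Lemma \ref{L.arr}(ii) then yield $T\le j+\tilde T+CW$.

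Similarly, $\tilde u(CW,\cdot)\ge1-\alpha$ on $\Sigma\cup\{u(j,\cdot)\ge\alpha\}$, and so $u(j,\cdot)\le\tilde u(CW,\cdot)+\alpha$. Lemma \ref{L.good}(ii) for $\tilde u$ yields $\tilde T\le(T-j)_++CW$. Hence, with overwhelming probability,
\begin{equation}\label{restart}
|(T-j)_+-\tilde T|\le CW.
\end{equation}

{\bf Step 2: Proof of \eqref{conc}.} Let $M_j:=\E[T\,|\,\F_j]$, so that $M_J=T$. The variable $\min\{T,j\}$ is $\F_j$-measurable, and the left-hand side of \eqref{restart} is always at most $CN$. So for any $m\ge2$,
\[
\big\|M_j-\min\{T,j\}-\Phi(\Xi(j),x)\big\|_{L^m}\le\big\|(T-j)_+-\tilde T\big\|_{L^m}\le C_mW.
\]
By \eqref{sets} and Lemma \ref{L.arr}(iv), we also have $\|\Phi(\Xi(j+1),x)-\Phi(\Xi(j),x)\|_{L^m}\le C_mW$. Thus $\|M_{j+1}-M_j\|_{L^m}\le C_mW$. Since $\Xi(0)$ is deterministic, also $\|M_0-\E T\|_{L^m}\le C_mW$. Burkholder's inequality now gives
\[
\|T-\E T\|_{L^m}\le C_mWJ^{1/2}.
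\]
Lemma \ref{L.arr}(iii) shows that $J\le C(1+\Phi(S,x))$, so \eqref{conc} follows from Markov's inequality.
\smallskip

{\bf Step 3: Proof of \eqref{dpp}.} Conditionally on $\F_j$, apply Step 2 to $\tilde T$, with $CN$ in place of $N$. Then use \eqref{restart} and the bound $|\Phi(\Xi,x)-\Phi(\Gamma(j),x)|\le CW$, which follows from \eqref{sets} and Lemma \ref{L.arr}(iv).
\end{proof}

\section{Front Speeds and the Proof of Theorem \ref{T.hom} in Case (a)}\label{S.hom}

For $e\in\bbS^{d-1}$ and $r\ge0$, let
\[
\Pi(x,e,r):=\{z\,|\,(z-x)\cdot e\le-r\},\qquad a_e(r):=\Phi(\Pi(0,e,r),0).
\]
The function $a_e$ is non-decreasing. Stationarity and Lemma \ref{L.arr} show that $|\Phi(\Pi(x,e,r),x)-a_e(r)|\le C$ for all $x$. So for closed $S\ne\emptyset$ and any ball $B$ centered at $x$ with radius at least $C_0(r+1)$, Lemma \ref{L.arr}(iv) gives
\begin{equation}\label{half}
\begin{aligned}
\Phi(S,x)&\le a_e(r)+C&&\text{if }\Pi(x,e,r)\cap B\subseteq S,\\
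\Phi(S,x)&\ge a_e(r)-C&&\text{if }S\cap B\subseteq\Pi(x,e,r).
\end{aligned}
\end{equation}

\begin{proposition}\label{P.speed}
For $f\in\RL$ there is $\mu:\bbS^{d-1}\to[1/C,C]$, with Lipschitz constant at most $C$, such that
\[
|a_e(r)-\mu(e)r|\le Cr^{1/2+3\beta}\qquad\text{whenever }r\ge2\text{ and }\Lambda\le(\ln r)^2.
\]
\end{proposition}

\begin{proof}
Let $r,r'\ge0$ be such that $n:=r+r'$ is large and $\Lambda\le(\ln n)^2$. We claim that
\begin{equation}\label{add}
|a_e(n)-a_e(r)-a_e(r')|\le Cn^{1/2+3\beta}.
\end{equation}
Let $B:=B_{C_0(n+1)}$, $N:=Cn$ with $C$ large, and $S:=\Pi(0,e,n)\cap\bar B_{N/2}$. Fix any $\omega$ for which Proposition \ref{P.fluct} holds. By \eqref{conc} and \eqref{half},
\[
\big|T^S(z)-a_e\big((n+z\cdot e)_+\big)\big|<E:=Cn^{1/2+3\beta}\qquad\text{for }z\in B.
\]

If $j:=\lceil a_e(r)+E\rceil$, then $\Pi(0,e,r')\cap B\subseteq\Gamma(j)$. So \eqref{dpp} and \eqref{half} give $T^S(0)\le j+a_e(r')+CE$. Hence $a_e(n)\le a_e(r)+a_e(r')+CE$.

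The opposite bound follows from monotonicity of $a_e$ unless both $a_e(r)$ and $a_e(r')$ exceed a large multiple of $E$. In that case let $j:=\lfloor a_e(r)-E\rfloor$. Then $\Gamma(j)\cap B\subseteq\Pi(0,e,r')$. Since also $\Phi(\Gamma(j),0)\le Cn$, \eqref{dpp} and \eqref{half} give $(T^S(0)-j)_+\ge a_e(r')-CE>0$. This proves \eqref{add}.

By \eqref{add} with $r'=r$, the limit $g(r):=\lim_{k\to\infty}2^{-k}a_e(2^kr)$ exists, and $|a_e(r)-g(r)|\le Cr^{1/2+3\beta}$ in the stated range. The function $g$ is non-decreasing, and it is additive by \eqref{add}. So $g(r)=\mu(e)r$. The bounds on $\mu$ follow from Lemma \ref{L.arr}(iii). Lemma \ref{L.arr}(iv) gives $|a_e(r)-a_{e'}(r)|\le C((r+1)|e-e'|+1)$, so $\mu$ is Lipschitz.
\end{proof}

We let $c^*:=1/\mu$. To compare $T^S$ with $\tau_S$ we double the variables, as in \cite{CDI}, with \eqref{dpp} serving as the equation for $T^S$.

\begin{proposition}\label{P.rate}
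Let $f\in\RL$, let $N$ be large with $\Lambda\le(\ln N)^{3/2}$, and let $\emptyset\ne S\subseteq B_N$ be compact. With overwhelming probability,
\[
\big|\min\{T^S,N\}-\min\{\tau_S,N\}\big|\le CN^{3/4+4\beta}\qquad\text{on }\R^d.
\]
\end{proposition}

\begin{proof}
Write $T:=T^S$ and $\tau:=\tau_S$, and let
\[
h:=N^{1/2},\qquad\ell:=N^{3/4},\qquad E:=N^{1/4+3\beta},\qquad\lambda:=N^{-1/4+4\beta}.
\]
Then $h^2/\ell\le E=o(\lambda h)$, and $|a_e(h)-\mu(e)h|\le CE$ by Proposition \ref{P.speed}. We assume that \eqref{dpp} holds with $CN$ in place of $N$. It suffices to show that the functions
\begin{align*}
\Psi_1(x,y)&:=\min\{T(x),N\}-(1+\lambda)\tau(y)-|x-y|^2/(2\ell),\\
\Psi_2(x,y)&:=\min\{\tau(y),N\}-(1+\lambda)T(x)-|x-y|^2/(2\ell)
\end{align*}
are at most $C_4\ell$ for a large constant $C_4$, and then to take $y=x$.

Assume that $\sup\Psi_i>C_4\ell$. Pick $(x,y)$ so that $\Psi_i(x,y)\ge\sup\Psi_i-1$ and $y$ maximizes $\Psi_i(x,\cdot)$. Since $\tau$ is Lipschitz, $|x-y|\le C\ell$. Since $\Psi_i(x,y)>0$, we have $|x|\le CN$. If $C_4$ is large, Lemma \ref{L.arr}(iii) also shows that $y\notin S$ and $T(x)\ge\ell$. Let $B:=B_{C_0(h+1)}(x)$.
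\smallskip

{\bf Case $i=1$:} Let $p:=(x-y)/\ell$. Since $\tau$ is a super-solution of \eqref{hj} at $y$, we have $p\neq0$ and $|p|\ge(1+\lambda)\mu(e)$ with $e:=p/|p|$. Let $t_*:=\min\{T(x),N\}$. From $\Psi_1(z,y)\le\Psi_1(x,y)+1$ we get
\[
\min\{T(z),N\}\le t_*+p\cdot(z-x)+|z-x|^2/(2\ell)+1\qquad\text{for all }z.
\]
On $\Pi(x,e,h)\cap B$, the right-hand side is at most $j:=\lceil t_*-|p|h+CE\rceil$, and $0\le j<N$. Hence $\Pi(x,e,h)\cap B\subseteq\Gamma(j)$. Now \eqref{dpp} and \eqref{half} give
\[
T(x)\le j+\mu(e)h+CE\le t_*-\lambda\mu(e)h+CE<t_*,
\]
a contradiction.
\smallskip

{\bf Case $i=2$:} Let $p:=(y-x)/\ell$ and $e:=p/|p|$ (any $e$ will do if $p=0$). The Hamiltonian in \eqref{hj} is positively homogeneous, so $\min\{\tau,N\}$ is a sub-solution. Thus $|p|\le\mu(e)$. From $\Psi_2(z,y)\le\Psi_2(x,y)+1$ we get
\[
(1+\lambda)(T(z)-T(x))\ge p\cdot(z-x)-|z-x|^2/(2\ell)-1\qquad\text{for all }z.
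\]
So on $B\setminus\Pi(x,e,h)$ we have $T>j:=\lfloor T(x)-\mu(e)h/(1+\lambda)-CE\rfloor$. Here $0\le j\le N$, because $\ell\le T(x)\le N$. Hence $\Gamma(j)\cap B\subseteq\Pi(x,e,h)$.

Since $T(x)-j\le Ch$, \eqref{dpp} first gives $\Phi(\Gamma(j),x)\le Ch$. Together with \eqref{half}, it then gives $T(x)-j\ge\mu(e)h-CE$. This contradicts the choice of $j$, because $E=o(\lambda h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.hom} in case (a)]
We only use that $f\in\RL$ with $\Lambda\le(\ln N)^{3/2}$. We may assume that $N$ is large. Pick $\beta$ with $\frac34+4\beta<\gamma$. With overwhelming probability, $u^S$ is $(N,N^\beta)$-good and Proposition \ref{P.rate} holds with $2N$ in place of $N$. Let $t\le N$.

If $t\ge\tau_S(x)+N^\gamma$, then $T^S(x)\le t-N^\gamma/2$. So $u(t,x)\ge u^S(t,x)\ge1-Ce^{-N^\gamma/C}$ by Lemma \ref{L.arr}(i).

If $t\le\tau_S(x)-N^\gamma$, then $T^S(x)\ge t+N^\gamma/2$. Lemma \ref{L.arr}(i) gives $u(0,\cdot)\le u^S(C\sqrt N,\cdot)+\alpha$, so $u(t,x)\le u^S(t+C\sqrt N,x)+\alpha$ by Lemma \ref{L.good}(ii). The first term on the right is less than $\alpha$. Otherwise Lemmas \ref{L.good}(i) and \ref{L.arr}(i) would give $T^S(x)\le t+C\sqrt N$. Thus $u(t,x)\le2e^{-C_*N^\beta}$.
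\end{proof}

\section{Case (b), and Proofs of Corollary \ref{C.hom} and Theorem \ref{T.model}}\label{S.b}

Assume now (R3)(b). Arbitrarily small values of $u$ then feel the randomness, so there is no explored set. We instead trap $f$ between two reactions from $\RL$.

After lowering $f_0$ near 0 at the outset, we may assume that $f_0(u)\le-Ku$ for small $u\ge0$, while still $\int_0^bf_0>0$. Let $\Lambda$ be large and $\vartheta:=e^{-\Lambda}$. Let $f^\pm:=f$ for $u>\tht$, and for $u\in[0,\tht]$ let
\[
f^+:=\max\{f,\ f_1(u)-2K(u-\vartheta)_+\},\qquad f^-:=\min\{f,\ -K\min\{u,\vartheta\}\}.
\]
On $[0,\tht]$ we have $-Ku\le f\le-u/K$ and $f_1\le0$. It follows that
\[
f_0\le f^-\le f\le f^+\le f_1,\qquad f^-\ge f-K\vartheta,
\]
that $f^+=f$ for $u\ge2\vartheta$, and that $f^-=f$ for $u\ge K^2\vartheta$. For $u\le\vartheta$ we have $f^+=f_1(u)$ and $f^-=-Ku$. Hence $f^\pm\in\RL$, with $3K$ in place of $K$ and with $p_0$ given by (R2) for $\delta/2$. So Sections \ref{S.prelim}--\ref{S.hom} apply to $f^\pm$, with the same $\phi$ and with constants independent of $\Lambda$.

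\begin{lemma}\label{L.weg}
Let $u^\pm$ solve \eqref{eq} with $f^\pm$ and the same initial datum. There is $C_5$ such that
\[
\E\big[u^+(t,x)-u^-(t,x)\big]\le Ce^{-\Lambda/C_5}\qquad\text{for all }x\in\R^d\text{ and }t\le e^{\Lambda/C_5}.
\]
\end{lemma}

\begin{proof}
Let $\alpha:=2K^2\vartheta$, $\sigma:=(K^2\alpha)^{1/K}$, and $r:=\sigma^{-1/(d+1)}$. Obtain $\omega'$ from $\omega$ by adding $\sigma$ modulo 1 to every $\xi_k$. Then $\omega'$ has the same law as $\omega$. With probability at least $1-Cr^d\sigma=1-C/r$, we have $\xi_k'=\xi_k+\sigma$ for all $k\in\bar B_{r+\rho}(x)$. On this event,
\[
f^+(z,u+\alpha,\omega)=f(z,u+\alpha,\omega)\le f^-(z,u,\omega')\qquad\text{for }z\in B_r(x)\text{ and }u\in[0,1].
\]
Indeed, for $u\le\tht/2$ the middle term is at most $f(z,u,\omega)-2K\vartheta$. For $u\in[\tht/2,1-\tht]$ it is at most $f(z,u,\omega)+K\alpha$, and $K\alpha=\sigma^K/K$. For $u\ge1-\tht$ it is at most $f(z,u,\omega)$.

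Lemma \ref{L.loc} now gives $u^+(t,x,\omega)\le u^-(t,x,\omega')+\alpha+C/r$ on this event, for $t\le r/C$. Taking expectations proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.hom} in case (b)]
Let $T^\pm,a_e^\pm,\mu^\pm_\Lambda$ correspond to $f^\pm$. Take $r:=e^{\Lambda/(3C_5)}$ and the initial set $\Pi(0,e,r)$. By Lemma \ref{L.weg}, with probability at least $1-Cr^{-2}$ we have $u^+(t,0)-u^-(t,0)\le\eps_0$ for all integers $t\le Cr$. On this event $T^-(0)\le T^+(0)+C$ by Lemma \ref{L.arr}(ii). Hence $a_e^-(r)\le a_e^+(r)+C$, and Proposition \ref{P.speed} gives
\[
\mu^-_\Lambda-\mu^+_\Lambda\le Cr^{-1/3}\le Ce^{-\Lambda/C}.
\]
The comparison principle shows that $\mu^+_\Lambda\le\mu^-_{\Lambda'}$ for all $\Lambda,\Lambda'$. So there is a Lipschitz $\mu$ with $\mu^+_\Lambda\le\mu\le\mu^-_\Lambda$ for all large $\Lambda$, and we let $c^*:=1/\mu$.

Given a large $N$, take $\Lambda:=(\ln N)^{3/2}$. The solutions of \eqref{hj} for the speeds $1/\mu^\pm_\Lambda$ then agree with $\tau_S$ up to a factor $1+1/N$. Since $u^-\le u\le u^+$, the theorem follows from the proof of case (a), applied to $f^\pm$ with some $\gamma'\in(\frac34,\gamma)$.
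\end{proof}

\begin{proof}[Proof of Theorem \ref{T.width} in case (b)]
Let $N=2^n$, $\Lambda:=(\ln N)^{3/2}$, and $W:=(\ln N)^{2d+4}$. By \eqref{good} and the Borel-Cantelli lemma, almost surely $u^-$ satisfies \eqref{LW} for all large $n$, with $\eta/2$ in place of $\eta$.

Next apply Lemma \ref{L.weg} and Markov's inequality at the points of a grid of mesh $1/N$ in $[1,N]\times B_{N^2}$. Together with the Lipschitz bounds on $u^\pm$, they show that almost surely $u^+-u^-\le C/N$ on this set for all large $n$. Outside $B_{N^2}$ we have $u^+\le C/N$ by Lemma \ref{L.loc}. So $u^-\le u\le u^-+\eta/2$ on $[N/2,N]\times\R^d$, and therefore $L_{u,\eta}(t)\le CW$ for $t\in[N/2,N]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.hom}]
On a given compact subset of space-time, Lemma \ref{L.loc} and the finite speed of propagation for \eqref{hj} allow us to replace $A$ by its intersection with a large ball. So let $A$ be bounded. Let $S\subseteq A$ be compact and non-empty, and let $n:=\lfloor1/\eps\rfloor$. For small $\eps$ we have
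\[
b\chi_{B_{r_0}(nS)}\le u_\eps(0,\eps\,\cdot)\le\chi_{B_{\sqrt n}(n\bar A)}.
\]
Apply Theorem \ref{T.hom} to $nS$ and to $n\bar A$, with $N=Mn$ for a large integer $M$ and with $m=2$. By the comparison principle and the Borel-Cantelli lemma, almost surely $u_\eps\to1$ locally uniformly on $\{\tau_S(x)<t<M\}$, and $u_\eps\to0$ locally uniformly on $\{t<\min\{\tau_{\bar A}(x),M\}\}$. Finally, let $M\to\infty$, and let $S$ converge to $\bar A$ in Hausdorff distance along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.model}]
Let $Q$ be the quantile function of $a_k$, and let $a_-$ and $a_+$ be the essential infimum and supremum of $a_k$.

In (i), write $a_k=Q(1-\xi_k)$, and let $f_0$ and $f_1$ be the cubics with thresholds $a_+$ and $a_-$. Then (H), (R1), and (R2) hold. If the distribution function is $\nu$-H\"older, then $Q(\xi+\sigma)-Q(\xi)\ge(\sigma/C)^{1/\nu}$. This gives (R3)(b) for small $\tht$ and large $K$.

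In (ii), write $a_k=Q(\xi_k)$, and let $f_0$ and $f_1$ have amplitudes $a_-$ and $a_+$. Then (H) and (R) hold, with (R3)(a).

In both cases the claims follow from Corollary \ref{C.hom} and Theorem \ref{T.width}.
\end{proof}

\end{document}
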